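\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\setlist{topsep=3pt,itemsep=0pt}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\nb}{\mathrm{N}}
\newcommand{\es}{\varnothing}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\St}{S_{t,t,t}}
\newcommand{\Rz}{Rz\k{a}\.{z}ewski}

\title{Counting weighted independent\\ sets beyond perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dyer, Jerrum, M\"uller and Vu\v{s}kovi\'c (2021) used the permanent to approximate the total
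weight of the independent sets in a (fork,\,odd hole)-free graph. Perfect matchings can now be
counted approximately in all graphs, and we ask which classes of graphs this brings within reach.

Up to quasi-polynomial time, we answer this for every class with finitely many forbidden induced
subgraphs. If one of them is a disjoint union of paths and subdivided claws, there is a randomised
approximation scheme, for arbitrary weights, whose running time grows as $n^{O(\log^2 n)}$.
Otherwise approximation is \textsf{NP}-hard. The algorithm is new even for finding a maximum weight
independent set, where it improves the bound $n^{O(\log^{19}n)}$ of Gartland et al.\ (2024).
We also obtain fully polynomial schemes for all fork-free graphs, for $P_6$-free graphs, and for
each of the tractable classes above when an induced biclique is excluded as well.
\end{abstract}

\section{Introduction}\label{sec:intro}

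Let $G$ be a graph on $n$ vertices with non-negative rational vertex weights $w(v)$, given in
binary.\footnote{Terminology is collected in Section~\ref{sec:prelim}.} We wish to approximate
\[ W(G)=\sum_{I\text{ independent}}\ \prod_{v\in I}w(v). \]
Large weights concentrate this sum on the largest independent sets. So the problem is at least as
hard as computing the independence number, and in line graphs it includes counting perfect matchings.

Jerrum, Sinclair and Vigoda~\cite{JSV} gave an FPRAS for the permanent, and hence for $W(G)$ in line
graphs of bipartite graphs. Dyer, Jerrum, M\"uller and Vu\v{s}kovi\'c~\cite{DJMV} extended this to
(claw,\,odd hole)-free graphs, and then to (fork,\,odd hole)-free graphs. Other algorithms allow odd
holes but restrict the weights. Dyer, Greenhill and M\"uller~\cite{DGM} treat claw-free graphs with
polynomially bounded weights. Jerrum~\cite{Jer} excludes an arbitrary subdivided claw, for bounded
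degree and a fixed common weight; see also Jerrum and Patel~\cite{JP}.

Odd holes were excluded in~\cite{DJMV} because no FPRAS was known for perfect matchings in
non-bipartite graphs. One has recently been given by OpenAI~\cite{OAI}, with a simplified proof by
Liu and Meng~\cite{LM}. We use it as a subroutine, and show that both exclusions can then be relaxed:
odd holes may be allowed, and the fork may be replaced by any graph for which the problem is not
already known to be \textsf{NP}-hard. The second step costs quasi-polynomial time.

Let $\cS$ be the set of graphs in which every component is a path or a subdivided claw, and let $L$
denote the length of the input.

\begin{thm}\label{thm:main}
Let $\cH$ be a finite set of graphs.
\begin{enumerate}[label=(\alph*)]
\item If $\cH\cap\cS\ne\es$, there is a randomised approximation scheme for $W(G)$ in $\cH$-free
graphs with running time $n^{O(\log^2n)}(L/\eps)^{O(1)}$.
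\item If $\cH\cap\cS=\es$, it is \textsf{NP}-hard to approximate $W(G)$ within a factor $2$ in
$\cH$-free graphs.
\end{enumerate}
\end{thm}

Part (b) follows at once from a theorem of Alekseev~\cite{Ale}, and shows that the range of part (a)
cannot be enlarged unless \textsf{NP} has randomised quasi-polynomial algorithms.

The optimisation counterpart of part (a) is due to Gartland, Lokshtanov, Masa\v{r}\'ik, Pilipczuk,
Pilipczuk and \Rz~\cite{GLMPPR}. They find a maximum weight independent set in time
$n^{O(\log^{19}n)}$ for any excluded $H\in\cS$, and $n^{O(\log^{16}n)}$ for a single subdivided claw.
Bourneuf, Masa\v{r}\'ikov\'a, Nadara and Pilipczuk~\cite{BMNP} removed one logarithm from the exponent.
We use the structural results of these two papers, but replace the algorithm by a much shorter one.
This gives the following, which does not depend on~\cite{OAI}. For excluded paths the same bound was
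obtained by Pilipczuk, Pilipczuk and \Rz~\cite{PPR}, following Gartland and Lokshtanov~\cite{GL}.

\begin{thm}\label{thm:mwis}
For every $H\in\cS$, an independent set maximising $\sum_{v\in I}w(v)$ in an $H$-free graph can be
found deterministically in time $n^{O(\log^2n)}L^{O(1)}$.
\end{thm}

One would like Theorem~\ref{thm:main}(a) to hold with polynomial running time, and we do not prove
this. It would give a randomised polynomial time algorithm for the independence number of $H$-free
graphs for all $H\in\cS$, which is open even for $H=P_7$. However, we obtain polynomial time in the
following cases.

\begin{thm}\label{thm:poly}
There is an FPRAS for $W(G)$ in each of the following classes:
\begin{enumerate}[label=(\alph*)]
\item $(H,K_{s,s})$-free graphs, for any fixed $H\in\cS$ and $s\ge2$;
\item fork-free graphs;
\item $P_6$-free graphs.
\end{enumerate}
\end{thm}

Part (b) is the theorem of~\cite{DJMV} with the condition on odd holes removed. Part (a) includes
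claw-free graphs and the bounded degree classes of~\cite{Jer}, now with arbitrary weights. The
corresponding optimisation results are due to Chudnovsky and \Rz~\cite{CR}, to Lozin and
Milani\v{c}~\cite{LozMil}, and to Grzesik, Klimo\v{s}ov\'a, Pilipczuk and Pilipczuk~\cite{GKPP}, and
our proofs rest on the structure found there. As far as we know, (b) and (c) cover every connected $H$
for which a maximum weight independent set in an $H$-free graph can currently be found in polynomial time.

Section~\ref{sec:strips} shows how to count over an extended strip decomposition.
Theorems~\ref{thm:main} and~\ref{thm:mwis} are proved in Section~\ref{sec:Hfree}, and the three parts
of Theorem~\ref{thm:poly} in Sections~\ref{sec:biclique}, \ref{sec:fork} and~\ref{sec:P6}.

\subsection{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. Let $G=(V,E)$ and $U\subseteq V$. Then $G[U]$ is the subgraph induced by
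$U$, and $G\sm U=G[V\sm U]$. The set of vertices outside $U$ with a neighbour in $U$ is $\nb(U)$, and
$\nb[U]=U\cup\nb(U)$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them,
and \emph{complete} if they are disjoint and all edges between them are present. We identify
components with their vertex sets.

We write $\cI(U)$ for the family of independent subsets of $U$, and $\alpha(U)$ for the largest size
of one. Let $w(I)=\prod_{v\in I}w(v)$ and $W(U)=\sum_{I\in\cI(U)}w(I)$. Thus $W(\es)=1$, $W(V)=W(G)$ and
\[ 1\le W(U)\le\Lambda,\qquad\text{where }\Lambda=\prod_{v\in V}(1+w(v)). \]
Vertices of weight zero may be deleted, so in a class that is \emph{hereditary} (closed under vertex
deletion) we assume that all weights are positive.

A graph is \emph{$\cH$-free} if no induced subgraph of it is isomorphic to a member of $\cH$. The path
on $k$ vertices is $P_k$, and $K_{s,s}$ is the complete bipartite graph, or \emph{biclique}. The
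\emph{subdivided claw} $S_{a,b,c}$ consists of three paths, with $a,b,c\ge1$ edges, sharing one end.
The \emph{claw} is $S_{1,1,1}$ and the \emph{fork} is $S_{1,1,2}$. If $H\in\cS$ has $t$ vertices, it is
an induced subgraph of the disjoint union of $t$ copies of $\St$. Hence
\begin{equation}\label{eq:copies}
\text{an $H$-free graph has no $t$ pairwise anticomplete induced copies of $\St$.}
\end{equation}

A \emph{randomised approximation scheme} for a quantity $W$ takes an instance and $0<\eps<1$, and
returns a number between $(1-\eps)W$ and $(1+\eps)W$ with probability at least $3/4$. It is an
\emph{FPRAS} if it runs in time polynomial in $L$ and $1/\eps$. The median of $O(\log(1/\gamma))$ runs
fails with probability at most $\gamma$. We always amplify subroutines in this way, so that all the
calls made by an algorithm succeed together with probability at least $3/4$. Implied constants may
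depend on the excluded graphs.

\section{Approximating $W(G)$ using strip decomposition}\label{sec:strips}

Extended strip decompositions were introduced by Chudnovsky and Seymour~\cite{CS}. Chudnovsky,
Pilipczuk, Pilipczuk and Thomass\'e~\cite{CPPT} reduced optimisation over such a decomposition to
maximum weight matching. We give a counting version of their reduction. Its inputs will only be
estimates, so it must avoid subtraction.

\subsection{Extended strip decomposition}

An \emph{extended strip decomposition} of $G$ consists of a \emph{host} graph $R$ and a partition of
$V$ into possibly empty sets $\eta(x)$, $\eta(e)$, $\eta(\Delta)$, indexed by the vertices $x$, edges $e$
and triangles $\Delta$ of $R$. For each edge $e$ and each end $x\in e$ there is also an \emph{interface}
$\eta(e,x)\subseteq\eta(e)$; the two interfaces of $e$ may overlap. If $e\neq e'$ share the end $x$, then
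$\eta(e,x)$ is complete to $\eta(e',x)$. Every other edge of $G$ between different parts joins
\begin{itemize}
\item $\eta(x)$ to $\eta(e,x)$, for an end $x$ of an edge $e$, or
\item $\eta(\Delta)$ to $\eta(e,x)\cap\eta(e,y)$, for an edge $e=xy$ of a triangle $\Delta$.
\end{itemize}
For an edge $e$, regarded as a pair of vertices, and $T\subseteq e$, let
\[ A(e,T)=\Big(\eta(e)\sm\bigcup_{x\in e\sm T}\eta(e,x)\Big)\ \cup\ \bigcup_{x\in T}\eta(x)\ \cup\
\begin{cases}\bigcup_{\Delta\supset e}\eta(\Delta)&\text{if }T=e,\\ \es&\text{otherwise.}\end{cases} \]
The sets $\eta(x)$, $\eta(\Delta)$ and $A(e,T)$ are the \emph{particles}. The decomposition is
\emph{rigid} if all interfaces are non-empty and $\eta(x)\ne\es$ for every isolated $x$. Then $R$ has at
most $2n$ vertices, and all our hosts will have $O(n)$ vertices. Intersecting every set with $U$
\emph{restricts} a decomposition of $G$ to one of $G[U]$, which need not be rigid.

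For every non-isolated vertex $x$ of $R$ choose an edge $e_x\ni x$, the \emph{owner} of $x$. The
interfaces $\eta(e,x)$ with $e\ne e_x$ are \emph{minor}. A \emph{pattern} $\phi$ assigns to each
non-isolated $x$ an edge $\phi(x)\ni x$, and we put $T_e=\phi^{-1}(e)\subseteq e$. Any two edges of a
triangle meet, so at most one of them has $T_e=e$. If none does, the triangle is \emph{free}.
The \emph{blocks} of $\phi$ are the particles
\[ A(e,T_e)\ \ (e\in E(R)),\qquad \eta(x)\ \ (x\text{ isolated}),\qquad
   \eta(\Delta)\ \ (\Delta\text{ free}). \]
An independent set $I$ meets at most one interface at each $x$. The \emph{pattern of $I$} has
$\phi(x)=e$ if $I$ meets $\eta(e,x)$, and $\phi(x)=e_x$ if $I$ meets no interface at $x$.

\begin{lemma}\label{lem:blocks}
The blocks of a pattern $\phi$ are pairwise anticomplete. The vertices in no block are those of the
interfaces $\eta(e,x)$ with $e\ne\phi(x)$. An independent set has pattern $\phi$ if and only if it lies
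in the union of the blocks and meets $\eta(\phi(x),x)$ whenever this interface is minor.
\end{lemma}
\begin{proof}
Each $\eta(x)$ and each $\eta(\Delta)$ is placed in exactly one block, and only $A(e,T_e)$ can meet
$\eta(e)$. So the blocks are disjoint, and omit exactly the stated vertices. In particular, a vertex of
$\eta(e,x)$ lies in a block only if $\phi(x)=e$. In that case no other interface at $x$ meets a block,
and $\eta(x)\subseteq A(e,T_e)$. Similarly, a vertex of both interfaces of $e$ lies in a block only if
$T_e=e$, and then $\eta(\Delta)\subseteq A(e,T_e)$ for all $\Delta\supset e$. Thus no edge joins two
blocks. The last assertion restates the definition of the pattern of an independent set.
\end{proof}

Let $f(e,T)$ be the total weight of the independent subsets of $A(e,T)$ that meet every minor
interface $\eta(e,x)$ with $x\in T$. Let $g(x)=W(\eta(x))$ and $g(\Delta)=W(\eta(\Delta))$.
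Lemma~\ref{lem:blocks} gives
\begin{equation}\label{eq:strip}
W(G)=\sum_\phi\ \prod_{e\in E(R)}f(e,T_e)\prod_{x\text{ isolated}}g(x)\prod_{\Delta\text{ free}}g(\Delta).
\end{equation}

\subsection{Reduction to perfect matchings}

\begin{thm}[OpenAI~\cite{OAI}; see also {\cite[Thm.\,1.1]{LM}}]\label{thm:pm}
There is an FPRAS for the number of perfect matchings in a simple graph.\qed
\end{thm}

We need a weighted form, which follows by standard constructions.

\begin{corollary}\label{cor:pm}
Given a graph with non-negative rational edge weights and a set $K$ of its vertices, there is an FPRAS
for the total weight of the matchings that cover $K$.
\end{corollary}
\begin{proof}
Add $j$ new vertices, joined by edges of weight 1 to all the old vertices outside $K$. Each matching
that covers $K$ and misses exactly $j$ vertices extends to $j!$ perfect matchings, and all perfect
matchings arise in this way. Summing over $j$, it suffices to treat perfect matchings. These all have
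the same size, so we may scale the weights to integers, and delete edges of weight 0.

Suppose $uv$ has weight $p$. Take an acyclic digraph with exactly $p$ paths from its source $\sigma$ to
its sink $\tau$, without parallel arcs or the arc $\sigma\tau$. Doubling the number of paths, or adding
one to it, takes $O(1)$ nodes, so $O(1+\log p)$ nodes suffice. Replace each internal node $z$ by an edge
$z^-z^+$, and each arc $yz$ by an edge $y^+z^-$, where $\sigma^+=u$ and $\tau^-=v$. Put this bipartite
graph in place of $uv$. A perfect matching uses its edges at both of $u,v$ or at neither. By acyclicity,
the arcs used form a $\sigma$--$\tau$ path in the first case, and there are none in the second. This
gives $p$ possibilities and one possibility, respectively. Now apply Theorem~\ref{thm:pm}.
\end{proof}

\subsubsection{Strip gadgets}

\begin{lemma}\label{lem:gadget}
There is an FPRAS for the right side of~\eqref{eq:strip} when $f$ and $g$ are replaced by any given
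non-negative rationals, provided that the values of $f(e,\es)$ and $g$ are positive.
\end{lemma}
\begin{proof}
For every edge $e=xy$ of $R$, add a new vertex $p_e$ adjacent to $x$ and $y$. Give the edges $xp_e$,
$yp_e$ and $xy$ the respective weights
\[ \frac{f(e,\{x\})}{f(e,\es)},\qquad \frac{f(e,\{y\})}{f(e,\es)},\qquad
   \frac{f(e,e)}{f(e,\es)\prod_{\Delta\supset e}g(\Delta)}. \]
A matching contains at most one of these three edges. Let $T_e$ be the set of vertices of $R$ that this
edge covers, or $\es$ if there is no such edge. This is a bijection from the matchings covering all
non-isolated vertices of $R$ to the patterns. The weight of a matching, multiplied by
\[ \prod_e f(e,\es)\prod_{x\text{ isolated}}g(x)\prod_\Delta g(\Delta), \]
is the corresponding term of~\eqref{eq:strip}, since each triangle that is not free is divided out
exactly once. Apply Corollary~\ref{cor:pm}.
\end{proof}

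\subsection{Recurrences}

A \emph{recurrence} for a non-empty set $U\subseteq V$ is an identity
\begin{equation}\label{eq:rec}
W(U)=\sum_i c_i\prod_{Q\in\cQ_i}W(Q),
\end{equation}
where each $c_i>0$, and each $\cQ_i$ is a family of \emph{pairwise disjoint proper} subsets of $U$.
There may be exponentially many terms. The recurrence is \emph{feasible} if only polynomially many
different sets $Q$ occur, and we have an FPRAS for its right side when the $W(Q)$ are replaced by
arbitrary positive rationals, supplied in a table. Two simple examples are the product over the
components of a disconnected $G[U]$, and
\begin{equation}\label{eq:branch}
W(U)=W(U\sm\{v\})+w(v)\,W(U\sm\nb[v])\qquad(v\in U).
\end{equation}
Strip decompositions give two more.

\begin{lemma}\label{lem:rec1}
Given an extended strip decomposition of $G[U]$ in which no particle is the whole of $U$, we can find
in polynomial time a feasible recurrence for $U$ whose sets are all subsets of particles.
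\end{lemma}
\begin{proof}
Choose any owners, and order the vertices. The sets counted by $f(e,T)$ are required to meet at most
two interfaces. Classify them by their first vertex in each of these. For a given choice of first
vertices, let $J$ be the set of chosen vertices, and let $F$ consist of the vertices that precede the
chosen one in at least one of these interfaces. The class is empty unless $J$ is an independent subset
of $A(e,T)\sm F$, and then its weight is
\[ w(J)\,W\big(A(e,T)\sm(F\cup\nb[J])\big). \]
Substitute the resulting expression for $f(e,T)$, which has at most $n^2$ terms, in~\eqref{eq:strip}.
Since blocks are disjoint we obtain a recurrence, and it is feasible by Lemma~\ref{lem:gadget}.
\end{proof}

The next lemma is needed only in Section~\ref{sec:biclique}. It is the reason for introducing owners.

\begin{lemma}\label{lem:rec2}
Suppose we are given an extended strip decomposition of $G$, a choice of owners, and a set $Y$
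containing every minor interface, such that $\alpha(Y\cap A)=O(1)$ for all particles $A$. Let $\cQ_J$ be
the set of components of $G\sm(Y\cup\nb(J))$. Then there is an FPRAS for
\begin{equation}\label{eq:rec2}
\sum_{J\in\cI(Y)}w(J)\prod_{Q\in\cQ_J}\xi(Q),
\end{equation}
given a table of positive rationals $\xi(Q)$ with an entry for every set that occurs in this sum.
\end{lemma}
\begin{proof}
Put $\xi(Q)=1$ for sets not in the table. For a particle $A$ and $J\in\cI(Y\cap A)$, let $\xi(A,J)$ be
$w(J)$ times the product of $\xi$ over the components of $G[A\sm(Y\cup\nb(J))]$. There are polynomially
many such pairs $(A,J)$. In~\eqref{eq:strip}, replace $f(e,T)$ by the sum of $\xi(A(e,T),J)$ over those
$J$ that meet every minor $\eta(e,x)$ with $x\in T$. Replace $g(x)$ by $\sum_J\xi(\eta(x),J)$, and
$g(\Delta)$ similarly. Lemma~\ref{lem:gadget} approximates the result, and we claim that it
equals~\eqref{eq:rec2}.

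By Lemma~\ref{lem:blocks}, multiplying out gives one term for each $J\in\cI(Y)$, namely the product of
$\xi(A,J\cap A)$ over the blocks $A$ of the pattern $\phi$ of $J$. A vertex in no block lies in some
$\eta(e,x)$ with $e\ne\phi(x)$. If $e\ne e_x$, it belongs to $Y$. If $e=e_x$, then $J$ meets
$\eta(\phi(x),x)$, so it belongs to $\nb(J)$. The blocks are pairwise anticomplete, so $\cQ_J$ consists
exactly of the components of the graphs $G[A\sm(Y\cup\nb(J\cap A))]$. This proves the claim.
\end{proof}

\subsubsection{Error analysis}

The disjointness in~\eqref{eq:rec} stops errors from growing with the depth of a recursion.

\begin{lemma}\label{lem:error}
Suppose we have a list of $N$ subsets of $V$, beginning with $\es$ and ending with $V$, and for each
non-empty member a feasible recurrence using only earlier members. Then $W(G)$ can be approximated in
time polynomial in $N$, $L$ and $1/\eps$.
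\end{lemma}
\begin{proof}
Let $\delta=\eps/(2n^2)$ and $\widehat W(\es)=1$. For each non-empty $U$ in turn, substitute the earlier
estimates in its recurrence, and let $\widehat W(U)$ approximate the result within a factor
$e^{\pm\delta}$. This allows for rounding to $O(\log(1/\delta))$ significant bits. We also move
$\widehat W(U)$ to the nearest point of $[1,\Lambda]$, which cannot increase its error as an estimate of
$W(U)$. Thus all numbers have polynomial length.

We claim that $|\ln\widehat W(U)-\ln W(U)|\le|U|^2\delta$. By induction, the logarithmic error in the
$i$th term of~\eqref{eq:rec} is at most $\delta\sum_{Q\in\cQ_i}|Q|^2\le\delta(|U|-1)|U|$. The terms are
positive, so the same bound holds for their sum, and the evaluation adds at most $\delta$. Hence
$\widehat W(V)$ is within a factor $e^{\pm\eps/2}$ of $W(G)$.
\end{proof}

\section{Approximating $W(G)$ in $H$-free graphs}\label{sec:Hfree}

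We will construct a list for Lemma~\ref{lem:error} with $n^{O(\log^2n)}$ members. The main task is to
reduce the size of an $\St$-free graph by a constant factor. We do this in two stages. First we make all
balls of radius $t$ small. Then we take a separator $\nb[X]$ and destroy the long induced paths starting
in $X$. Every component that still meets the separator is then confined to one ball.

\subsection{Branching}

To \emph{branch} on $v\in U$ is to apply~\eqref{eq:branch}. Repeated branching produces a binary tree of
sets, and we call the step from $U$ to $U\sm\nb[v]$ an \emph{inclusion}. A path from the root has at most
$n$ steps, and a leaf is determined by the positions of the inclusions on its path. So
\begin{equation}\label{eq:leaves}
\text{a tree with at most $d$ inclusions on each path has at most $(n+1)^d$ leaves.}
\end{equation}
This way of bounding a branching process is taken from~\cite{GL,PPR}. The next lemma is a simple
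instance. Its use for disconnected $H$ goes back to~\cite{GL}; see also~\cite{GLMN}.

\begin{lemma}\label{lem:destroy}
Fix $q$ and $r$. Let $\cF$ be a family of non-empty subsets of $U$, each of size at most $r$, with no
$q+1$ members pairwise anticomplete. Then we can branch from $U$, with $O(\log n)$ inclusions on each
path and polynomial time per node, so that no leaf contains a member of $\cF$.
\end{lemma}
\begin{proof}
At a node $U'$, let $\cF'$ consist of the members contained in $U'$, and suppose $\cF'\ne\es$. Choose a
maximal pairwise anticomplete subfamily of $\cF'$. Its union has at most $qr$ vertices, and every member
of $\cF'$ meets $\nb[v]$ for one of these vertices $v$. Branch on a $v$ for which $\nb[v]$ meets at least
$|\cF'|/(qr)$ members. An inclusion multiplies $|\cF'|$ by at most $1-1/(qr)$, and $|\cF|\le n^r$.
\end{proof}

\subsection{Structure of $\St$-free graphs}

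Fix $t$. We quote two results, both specialised to the measure that counts the vertices of a set $B$.

\begin{thm}[Bourneuf et al.~{\cite[Thm.\,3]{BMNP}}]\label{thm:BMNP}
Given an $\St$-free graph $G$ and $B\subseteq V$, we can find in polynomial time a set $S$ of at most
$3t+11$ vertices, and a rigid extended strip decomposition of $G\sm\nb[S]$ in which each particle has at
most $|B|/2$ vertices of $B$.\qed
\end{thm}

\begin{lemma}[Gartland et al.~{\cite[Lemma 1.8]{GLMPPR}}]\label{lem:GLMPPR}
There is a constant $c_t$ with the following property. Suppose we are given an $\St$-free graph $G$, a
set $B\subseteq V$, a number $\tau\ge|B|$, a vertex $v$, and a rigid extended strip decomposition of
$G\sm\{v\}$ in which each particle has at most $\tau/2$ vertices of $B$. Then we can find in polynomial
time either a rigid extended strip decomposition of $G$ with the same bound, or a set $Z$ of at most
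$c_t$ vertices such that each component of $G\sm\nb[Z]$ has at most $0.99\tau$ vertices of $B$.\qed
\end{lemma}

They combine just as in the proof of~\cite[Thm.\,1.7]{GLMPPR}. Let $c=c_t+3t+11$.

\begin{corollary}\label{cor:structure}
Given an $\St$-free graph $G$ and $B\subseteq V$, we can find in polynomial time
\begin{enumerate}[label=(\roman*)]
\item a rigid extended strip decomposition of $G$ in which each particle has at most $|B|/2$ vertices of
$B$, or
\item a set $X\subseteq V$ with $|X|\le c$ such that each component of $G\sm\nb[X]$ has at most $0.99|B|$
vertices of $B$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:BMNP}, and restore the vertices of $\nb[S]$ one at a time by
Lemma~\ref{lem:GLMPPR}, always with $\tau=|B|$. If all are restored we have (i). Otherwise we obtain a
set $Z$ in an intermediate graph $G'$. Then $G\sm\nb[S\cup Z]$ is an induced subgraph of $G'\sm\nb[Z]$,
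so $X=S\cup Z$ satisfies (ii).
\end{proof}

\subsection{Counting in $\St$-free graphs}

\begin{lemma}\label{lem:round}
Let $G[U]$ be $\St$-free, with $|U|=m\ge1$. In time $n^{O(\log n)}$ we can construct feasible recurrences
which, applied successively, express $W(U)$ in terms of values $W(Q)$ with $Q\subseteq U$ and
$|Q|\le0.99m$.
\end{lemma}

The proof occupies the rest of this subsection. For $z\in U'\subseteq U$, the \emph{ball} about $z$ in
$U'$ is the set of vertices at distance at most $t$ from $z$ in $G[U']$.

\subsubsection{Shrinking the balls}

Start with $U'=U$. If the current set $U'$ has a ball $B$ with $|B|>m/2$, apply
Corollary~\ref{cor:structure} to $G[U']$ and $B$. In case (i), each particle omits more than $m/4$ vertices
of $U'$. We apply Lemma~\ref{lem:rec1}, and have finished with $U'$.

In case (ii) we will branch, measuring progress by counting paths between pairs of vertices, as
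in~\cite{PPR}. For $(u,u')\in U\times U$, let $p(u,u')$ be the number of \emph{short} paths from $u$ to
$u'$, meaning paths in $G[U']$ with at most $2t$ edges. A single vertex counts as a path, and $p(u,u')=0$
unless $u,u'\in U'$. Let
\[ \Psi(U')=\sum_{(u,u')\in U\times U}\ln\big(1+p(u,u')\big). \]
Then $0\le\Psi(U')\le(2t+1)m^2\ln(m+1)$, and deleting vertices does not increase $\Psi$.

Every pair in $B\times B$ has $p(u,u')\ge1$. At most $0.99|B|^2$ of these pairs lie within one component
of $G[U']\sm\nb[X]$. For each of the remaining pairs, of which there are at least
$|B|^2/100\ge m^2/400$, every short path meets $\nb[X]$. So for each of them there is an $x\in X$ such
that $\nb[x]$ meets at least a fraction $1/c$ of its short paths. Hence one vertex $v\in X$ has this
property for at least $m^2/(400c)$ pairs. We find $v$ by listing the short paths, and branch on it.

For each of these pairs, the inclusion replaces $1+p$ by at most
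\[ 1+p-p/c\ \le\ (1+p)\big(1-1/(2c)\big), \]
since $p\ge1$. So the inclusion decreases $\Psi$ by at least $m^2/(800c^2)$. We treat both children of
$U'$ in the same way. Every path in the resulting tree has at most $800c^2(2t+1)\ln(m+1)$ inclusions.

\subsubsection{Cutting the legs}

It remains to deal with a non-empty leaf $U'$ in which every ball has at most $m/2$ vertices. Apply
Corollary~\ref{cor:structure} to $G[U']$, this time with $B=U'$. In case (i), each particle has at most
$|U'|/2$ vertices, and we finish by Lemma~\ref{lem:rec1}.

In case (ii), keep $U'$ and $X\subseteq U'$ fixed. A \emph{leg} at $x\in X$ is a set
$\{a_1,\dots,a_t\}\subseteq U'$ such that $(x,a_1,\dots,a_t)$ is an induced path. Three pairwise
anticomplete legs at the same $x$ would, with $x$, induce $\St$ in $G[U']$. So no $2c+1$ legs are
pairwise anticomplete. Apply Lemma~\ref{lem:destroy} to the family of all legs, and consider a leaf
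$U''\subseteq U'$ of the tree obtained. It contains no leg, whether or not it contains any vertex of $X$.

We claim that every component $C$ of $G[U'']$ has at most $0.99m$ vertices. If $C$ avoids $\nb[X]$, it
lies in a component of $G[U']\sm\nb[X]$, and the claim holds. Otherwise $C$ meets $\nb[x]$ for some
$x\in X$, and $G[C\cup\{x\}]$ is connected. A shortest path in this graph from $x$ to any $u\in C$ is
induced. It has fewer than $t$ edges, since otherwise the $t$ vertices following $x$ would be a leg
contained in $U''$. Thus $C$ lies in the ball about $x$ in $U'$, and $|C|\le m/2$.

If $G[U'']$ is disconnected we use the product over its components, and otherwise $U''$ is already
small enough. The two stages together have $O(\log n)$ inclusions on each path, and take polynomial time
per node. By~\eqref{eq:leaves}, this proves Lemma~\ref{lem:round}.\qed

\subsection{Counting in $H$-free graphs}

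\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Let $H\in\cH\cap\cS$ have $t$ vertices. By~\eqref{eq:copies}, Lemma~\ref{lem:destroy} applies to the
family of vertex sets inducing $\St$. This gives a tree with $n^{O(\log n)}$ leaves, each inducing an
$\St$-free graph. Apply Lemma~\ref{lem:round} to each non-empty leaf, then to each non-empty set that
results, and so on. After $O(\log n)$ rounds all the sets are empty. Each round multiplies the number of
sets by $n^{O(\log n)}$, so we create $n^{O(\log^2n)}$ sets and recurrences in all. List the sets in
order of size, and apply Lemma~\ref{lem:error}.

(b) Alekseev~\cite{Ale} showed that computing $\alpha=\alpha(V)$ in $\cH$-free graphs is
\textsf{NP}-hard when $\cH$ is finite and disjoint from $\cS$; see also~\cite[Sec.\,1]{GLMPPR}. If every
vertex has weight $\lambda=2^{n+3}$, then $\lambda^\alpha\le W(G)\le2^n\lambda^\alpha$. So any estimate
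within a factor 2 determines $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mwis}]
The construction of the recurrences above is deterministic. Each of them comes from a partition of
$\cI(U)$ into classes, where a class consists of all unions of a fixed set $J$ with one member of
$\cI(Q)$ for each $Q\in\cQ_i$. So they remain valid for the maximum of $\sum_{v\in I}w(v)$ if sums are
replaced by maxima and products by sums. In Lemma~\ref{lem:gadget}, quotients become differences, and an
edge is omitted when the family counted by its $f(e,T)$ is empty. We then need a maximum weight matching
covering a given set of vertices, which can be found exactly in polynomial time~\cite{Edm}. An optimal
set is recovered by tracing back the choices that attain the maxima.
\end{proof}

\subsection{Approximating $W_\alpha(G)$}

Let $W_\alpha(G)$ be the total weight of the independent sets of maximum size $\alpha$, where the weights
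are positive. The scaling argument of~\cite[Sec.\,2.5]{DJMV} applies to all our classes. We find $\alpha$
as in the proof of Theorem~\ref{thm:main}(b). If $G_\lambda$ is $G$ with its weights multiplied by
$\lambda\ge1$, then
\[ W_\alpha(G)\le W(G_\lambda)/\lambda^\alpha\le W_\alpha(G)+\Lambda/\lambda. \]
Since $W_\alpha(G)\ge\prod_v\min\{1,w(v)\}$, a $\lambda$ of polynomial length makes the relative error at
most $\eps/3$. So Theorems~\ref{thm:main}(a) and~\ref{thm:poly} imply the same results for $W_\alpha(G)$.

\section{Approximating $W(G)$ in $(H,K_{s,s})$-free graphs}\label{sec:biclique}

Fix $H\in\cS$ and $s\ge2$. To obtain a list of polynomial length, we decompose $G$ into sets whose
neighbourhoods have bounded independence number. This follows the plan used for optimisation
in~\cite{ACPR,CR}.

\subsection{Structure of $(H,K_{s,s})$-free graphs}

Call an interface \emph{small} if its independence number is less than $s$. In a $K_{s,s}$-free graph,
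all but at most one of the interfaces at a host vertex are small, since they are complete to each other.
So we can, and do, choose the owners so that every minor interface is small. We use the following
results, of which the first two build on work of Hajebi and Spirkl~\cite{HS}.

\begin{lemma}[Chudnovsky and \Rz~{\cite[Lemmas 3.3, 3.6 and 3.7]{CR}}]\label{lem:CR}
Fix $q,r,t$, and let $G$ be $K_{s,s}$-free.
\begin{enumerate}[label=(\roman*)]
\item Given a family of non-empty vertex sets of size at most $r$, no $q$ of them pairwise anticomplete,
we can find in polynomial time a set $Z$ meeting all of them, with $\alpha(Z)=O(1)$.
\item If $G$ is also $\St$-free and $M\subseteq V$, we can find in polynomial time a set $Z$ with
$\alpha(Z)=O(1)$, and an extended strip decomposition of $G\sm Z$, with a host of size $O(n)$, in which
each particle has at most $|M|/2$ vertices of $M$.
\item In any extended strip decomposition of $G$, let $Y$ be the union of the small interfaces. Then
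$\alpha(Y\cap A)\le2(s-1)$ for every particle $A$. Every component $C$ of $G\sm Y$ lies in a particle, and
has $\alpha(\nb(C))\le2(s-1)$.\qed
\end{enumerate}
\end{lemma}

Part (ii) also holds with ``$H$-free'' in place of ``$\St$-free'': by~\eqref{eq:copies}, we can first use
(i) to delete a set meeting all induced copies of $\St$. Let $a$ be the resulting constant bound on
$\alpha(Z)$, and put $b=a+1+2(s-1)$.

\subsection{The decomposition tree}

We construct a rooted tree whose nodes are non-empty sets $D\subseteq V$ satisfying
\begin{equation}\label{eq:boundary}
\alpha(\nb(D))\le4b.
\end{equation}
The root is $V$. Given a node $D$, find a maximum independent subset $M$ of $\nb(D)$ by exhaustive search.
Apply Lemma~\ref{lem:CR}(ii), in its $H$-free form, to $G'=G[\nb[D]]$ and $M$. Add one vertex of $D$ to
the set $Z$ obtained, and restrict the decomposition to $G'\sm Z$. Let $Y$ be the union of its small
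interfaces. The children of $D$ are the non-empty sets $C\cap D$, where $C$ is a component of
$G'\sm(Z\cup Y)$.

Let us verify~\eqref{eq:boundary} for a child $C\cap D$. By Lemma~\ref{lem:CR}(iii), we have
$|M\cap C|\le|M|/2\le2b$, and the neighbourhood $P$ of $C$ in $G'$ has $\alpha(P)\le b$. If $M'$ is an
independent subset of $C\cap\nb(D)$, then $M'\cup(M\sm(C\cup P))$ is an independent subset of $\nb(D)$.
As $M$ is maximum,
\[ |M'|\le|M\cap C|+|M\cap P|\le3b. \]
Since $\nb(C\cap D)\subseteq P\cup(C\cap\nb(D))$, we get $\alpha(\nb(C\cap D))\le4b$, as required.

The children of $D$ are pairwise anticomplete, and their union $D\sm(Z\cup Y)$ omits a vertex of $D$. So
the tree has at most $n$ nodes, and is built in polynomial time.

\subsection{Counting over the tree}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(a)]
A \emph{piece} of a node $D$ is a component of $G[D\sm\nb(J)]$, where $J$ is an independent set disjoint
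from $D$. Only $J\cap\nb(D)$ matters, so by~\eqref{eq:boundary} there are $O(n^{4b+2})$ pieces in all,
and we can list them.

Let $U$ be a piece of $D$, defined by $J_0$, and let $Z,Y$ be the sets used at $D$. Classifying the
independent subsets of $U$ by their intersections with $Z$ and $Y$ gives
\begin{equation}\label{eq:piece}
W(U)=\sum_{J_1\in\cI(Z\cap U)}w(J_1)\sum_{J_2\in\cI(Y\cap U_1)}w(J_2)\prod_Q W(Q),
\end{equation}
where $U_1=U\sm(Z\cup\nb(J_1))$, and $Q$ runs over the components of $G[U_1\sm(Y\cup\nb(J_2))]$.

Every such $Q$ is a piece of a child of $D$. Indeed, $J=J_0\cup J_1\cup J_2$ is independent and disjoint
from all the children. The children are pairwise anticomplete, so the components induced by
$D^*=D\sm(Z\cup Y\cup\nb(J))$ are pieces of children. Also $U_1\sm(Y\cup\nb(J_2))=U\cap D^*$ is a union of
these components, because $U$ is a component of $G[D\sm\nb(J_0)]$ and $D^*\subseteq D\sm\nb(J_0)$.

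In particular, if $U$ avoids $Z\cup Y$, then $U$ is itself a piece of a child, and we treat it there.
Otherwise every $Q$ is a proper subset of $U$, and~\eqref{eq:piece} is a recurrence. Its outer sum has
polynomially many terms. Lemma~\ref{lem:rec2} applies to each inner sum, using the restriction of the
decomposition to $U_1$, the same owners, and the set $Y\cap U_1$. So the recurrence is feasible.

Finally, the components of $G$ are the pieces of the root. Apply Lemma~\ref{lem:error} to the list
consisting of $\es$, all the pieces and $V$, in order of size.
\end{proof}

\section{Approximating $W(G)$ in fork-free graphs}\label{sec:fork}

Since $K_{3,3}$ contains a claw, Theorem~\ref{thm:poly}(a) gives an FPRAS for claw-free graphs. We pass to
fork-free graphs by the method of~\cite[Sec.\,3]{DJMV}, which derives from~\cite{LozMil}. The argument is
short, so we include it.

A set $M\subseteq V$ is a \emph{module} if every vertex outside $M$ is adjacent to all or none of $M$. A
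graph is \emph{prime} if its only modules are $V$ and the sets with at most one vertex.

\begin{thm}[Dyer, Jerrum, M\"uller and Vu\v{s}kovi\'c~{\cite[Thm.\,4]{DJMV}}]\label{thm:prime}
If $v$ is a vertex of a prime fork-free graph $G$, then all prime induced subgraphs of $G\sm\nb[v]$ are
claw-free.\qed
\end{thm}

For any set $M=\{v_1,\dots,v_k\}$, classifying its non-empty independent subsets by their first vertex gives
\begin{equation}\label{eq:first}
W(M)-1=\sum_{i=1}^k w(v_i)\,W\big(\{v_{i+1},\dots,v_k\}\sm\nb(v_i)\big).
\end{equation}

\begin{lemma}\label{lem:modules}
Let $\cC$ be hereditary. If there is an FPRAS for $W$ in the prime graphs of $\cC$, with arbitrary
non-negative weights, then there is one in all of $\cC$.
\end{lemma}
\begin{proof}
While $G$ has more than one vertex, find a smallest module $M$ with $|M|\ge2$. This can be done by
computing, for each pair of vertices, the least module containing it. Every module of $G[M]$ is a module
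of $G$, so $G[M]$ is prime. Delete all but one vertex of $M$, and give that vertex the weight $W(M)-1$ of
the non-empty independent subsets of $M$. The new graph is in $\cC$ and has the same value of $W$.

Each value of $W$ on the right of~\eqref{eq:first} is obtained from the prime graph $G[M]$ by setting
some weights to zero. So we can estimate $W(M)-1$ within a factor $e^{\pm\eps/(2n)}$, including rounding
to $O(\log(n/\eps))$ significant bits. Changing one weight by this factor changes $W$ by at most the same
factor. After fewer than $n$ steps one vertex $v$ remains, and $1+w(v)$ is within $e^{\pm\eps/2}$ of
$W(G)$. By the same reasoning, each weight is always within $e^{\pm\eps/2}$ of $W(U)-1$, where $U$ is the
set of original vertices it represents. So the weights have polynomial length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(b)]
Let $\cC$ be the class of graphs whose prime induced subgraphs are all claw-free. By
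Lemma~\ref{lem:modules}, there is an FPRAS in $\cC$. If $G$ is prime and fork-free, take $M=V$
in~\eqref{eq:first}. By Theorem~\ref{thm:prime}, every set on the right induces a graph in $\cC$, so there
is an FPRAS for prime fork-free graphs. A second application of Lemma~\ref{lem:modules} completes the proof.
\end{proof}

\section{Approximating $W(G)$ in $P_6$-free graphs}\label{sec:P6}

This case needs no matchings. The dynamic program behind~\cite{GKPP} can be made to generate every
independent set, but it may generate some of them many times. A theorem on Boolean circuits allows us to
count each only once.

\begin{thm}[Grzesik et al.~\cite{GKPP}]\label{thm:GKPP}
Given a $P_6$-free graph $G$, we can compute in polynomial time a family $\cF$ of vertex sets with the
following property. For every maximal independent set $I$, there is a chordal graph, obtained from $G$ by
adding edges not incident with $I$, whose maximal cliques all belong to $\cF$.\qed
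\end{thm}

A \emph{DNNF} is a circuit of AND and OR gates whose inputs are variables or their negations, in which
different inputs to an AND gate involve disjoint sets of variables.

\begin{thm}[Meel and de Colnet~\cite{MdC}]\label{thm:DNNF}
There is an FPRAS for the number of satisfying assignments of a DNNF.\qed
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:poly}(c)]
Represent subsets of $V$ by Boolean variables $x_v$. For every component $C$ of a graph $G\sm K_0$ with
$K_0\in\cF\cup\{\es\}$, and every $J\subseteq\nb(C)$ with $|J|\le1$, we define a gate $\Gamma(C,J)$ on the
variables of $C$, by induction on $|C|$. It is the OR, over all $K\in\cF$ and $J'\subseteq K\cap C$ such that
\[ \nb(C)\subseteq K,\qquad K\cap C\ne\es,\qquad |J\cup J'|\le1, \]
of
\[ \bigwedge_{v\in J'}x_v\ \wedge\bigwedge_{v\in(K\cap C)\sm J'}\neg x_v\ \wedge\
   \bigwedge_{C'}\Gamma\big(C',(J\cup J')\cap\nb(C')\big). \]
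Here $C'$ runs over the components of $G[C\sm K]$. These are components of $G\sm K$, since
$\nb(C)\subseteq K$. An empty OR is false. The output is the AND of the gates $\Gamma(C,\es)$ over the
components $C$ of $G$. This is a DNNF of polynomial size. By induction, $\Gamma(C,J)$ accepts only
independent subsets of $C\sm\nb(J)$, so the circuit accepts only independent sets.

Conversely, let $I$ be independent. Extend it to a maximal independent set, and let $G^+$ be the chordal
graph given by Theorem~\ref{thm:GKPP}. Each clique of $G^+$ has at most one vertex of $I$. We claim that
$\Gamma(C,I\cap\nb(C))$ accepts $I\cap C$ whenever $C$ is a component of $G\sm K_0$, and $K_0$ is empty or a
maximal clique of $G^+$. In a clique tree of $G^+$, the cliques meeting the connected set $C$ form a
subtree, as do the cliques containing any given vertex of $\nb(C)\subseteq K_0$. These subtrees intersect
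pairwise, so they have a common node $K$. This $K$, with $J'=I\cap K\cap C$, is one of the choices above,
and the claim follows by induction on $|C|$. Thus the circuit accepts exactly $\cI(V)$.

It remains to insert the weights. Write $w(v)=p_v/q_v$ with positive integers $p_v,q_v$. Let $y_v$ be a
string of $\ell$ new variables, read as a binary integer, where $2^\ell>\max\{p_v,q_v\}$. Replace the input
$x_v$ by $x_v\wedge(y_v<p_v)$, and the input $\neg x_v$ by $\neg x_v\wedge(y_v<q_v)$. Each comparison is an
OR of at most $\ell$ conjunctions of literals, so we still have a DNNF of polynomial size. Every
alternative in $\Gamma(C,J)$ involves all the variables of $C$, so each independent set $I$ now
corresponds to $\prod_{v\in I}p_v\prod_{v\notin I}q_v$ satisfying assignments. Their total number is
$W(G)\prod_vq_v$, and Theorem~\ref{thm:DNNF} applies.
\end{proof}

\end{document}
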